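\documentclass[letterpaper,12pt]{llncs}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Point Location beyond the Plane:\\ Logarithmic Query Time with Half the Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
We show that point location in a polyhedral subdivision of $\R^d$ with $n$ simplicial facets can be supported in $O(\lg n)$ time\footnote{Throughout, $\lg x$ stands for $\max\{1,\log_2 x\}$.} using $O(n^{d/2+\eps})$ words, for every fixed $d\ge 2$ and $\eps>0$.
The cells need not be convex.
The best previous space bound that we know of, $O(n^{d-1})$, dates from 1996.
Our bounds also hold for $n$ disjoint semi-algebraic cells of constant complexity.

For convex subdivisions of $\R^3$ we lower the space further, to $O(n^{5/4+\eps})$.
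For triangulations in $\R^d$ whose dual graphs have separators of size $O(n^{\alpha})$ with $\alpha<2/d$, we obtain logarithmic query time from an index of $o(n)$ words.
All results are for the real RAM.
Whether linear space suffices for every convex subdivision of $\R^3$ remains open.
\end{abstract}

\section{Introduction}

In the point location problem, a subdivision of space is preprocessed so that the cell containing a query point can be reported quickly.
The planar case is well understood: $O(n)$ words suffice for $O(\lg n)$ query time~\cite{ki83,egs86,st86}.
Bose, Chen, He, Maheshwari and Morin~\cite{bchmm} showed that even this much storage is unnecessary.
Once the vertices have been suitably permuted, an index of $o(n)$ bits gives the same query time.

Far less is known in three dimensions.
For convex subdivisions, Preparata and Tamassia~\cite{pt92} achieved $O(\lg^2 n)$ query time with $O(n\lg^2 n)$ space, and Goodrich and Tamassia~\cite{gt98} reduced the space to $O(n\lg n)$.
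Chazelle~\cite{ch85} had obtained the same query time in linear space for subdivisions whose vertical order is acyclic.
Faster queries are possible when the coordinates are bounded integers~\cite{cp09}.
Whether $O(n)$ space and $O(\lg n)$ time can be had together is Problem~13 of The Open Problems Project~\cite{topp}.

The known space bounds become much larger if we insist on logarithmic time, allow nonconvex cells, or move to higher dimensions.
Pellegrini~\cite{pe96} locates a point among $n$ interior-disjoint $(d-1)$-simplices in $O(\lg n)$ time with $O(n^{d-1})$ space.
For semi-algebraic sets, which may overlap, Agarwal, Aronov, Ezra and Zahl~\cite{aaez21} achieve the same time with $O(n^{d+\eps})$ space.
To our knowledge these are the best bounds for logarithmic query time on real inputs.
In particular, nothing below $O(n^2)$ was known even for convex subdivisions of $\R^3$.

Two obstacles stand in the way.
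First, Chazelle~\cite{ch84} constructed a polyhedron that cannot be cut into fewer than $\Omega(n^2)$ convex pieces, so no decision tree with linear tests has subquadratic size.
Second, the index of Bose et al.\ rests on planar separators, whereas the dual graph of a tetrahedral mesh may have no separator of size $n^{1-\gamma}$ for any fixed $\gamma>0$~\cite{lz17}.

In this paper we avoid the first obstacle by using algebraic tests, and by charging only the faces of dimension $d-2$ for the cost of partitioning space.
We avoid the second by applying planar separators to those parts of a mesh whose cross-section does not change over an interval of heights.

\subsection{Our Results}

A {\em polyhedral subdivision} of $\R^d$ is given by $n$ closed $(d-1)$-simplices, its {\em facets}, such that the relative interior of each facet is disjoint from all the others.
This holds in every simplicial complex.
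The {\em cells} are the connected components of the complement, and they may be arbitrarily complicated.

Our main result (Theorem~\ref{thm:main}) is that point location in any polyhedral subdivision can be supported in $O(\lg n)$ time with $O(n^{d/2+\eps})$ space.
This improves the exponent $d-1$ in every dimension $d\ge 3$.
For example, membership in a nonconvex polyhedron in $\R^3$ can be tested in logarithmic time with $O(n^{3/2+\eps})$ space.
The same bounds hold for $n$ disjoint semi-algebraic sets of constant complexity, where the previous exponent was $d$.

We then combine this structure with graph separators.
For convex subdivisions of $\R^3$ the space drops to $O(n^{5/4+\eps})$ (Theorem~\ref{thm:convex}).
For triangulations with separators of size $O(n^\alpha)$, $\alpha<2/d$, it drops to an index of $o(n)$ words over the permuted simplices (Theorem~\ref{thm:index}).
This last result carries the approach of Bose et al.\ into higher dimensions, although our index is sublinear in words and not in bits.

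The proof of the main result uses polynomial partitioning~\cite{gk15,gu15}.
A facet that crosses a region of the partition either has part of its boundary there, or slices through the region.
This distinction was used for triangles in $\R^3$ by Aronov, Miller and Sharir~\cite{ams20} to eliminate depth cycles, and by Ezra and Sharir~\cite{es22} for ray shooting.
We add two ideas.
The number of the cell containing a query point splits as a {\em sum}, with one term for each kind of facet, so the two kinds can be searched independently.
Moreover, the slicing facets can be searched with two queries in dimension $d-1$, one on the floor of the region and one on its ceiling.

\section{Preliminaries}

We work in the real RAM and measure space in words.
We bound space and query time, and do not analyze preprocessing time.
Hidden constants depend on $d$, on $\eps$ and on the complexity of a single input object.

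\subsection{Semi-Algebraic Sets}
\label{sec:semi}

A set has {\em constant complexity} if it is a Boolean combination of $O(1)$ polynomial inequalities of degree $O(1)$.
Such a set is stored in $O(1)$ words, and membership is tested in $O(1)$ time.
It has $O(1)$ connected components, each of constant complexity.
A set defined from such sets by a first-order formula of constant length again has constant complexity~\cite{bpr06}.
We write $Z(p)$ for the real zero set of a polynomial $p$, and $\one_A$ for the indicator function of a set $A$.

A statement holds {\em almost everywhere} in $\R^d$ if it fails only on a semi-algebraic set of dimension less than $d$.
It suffices to design structures that are correct almost everywhere, by the following standard device.
Our algorithms access the query point $q$ only through the signs of nonzero polynomials whose degree is at most some constant $\Delta$.
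We evaluate these signs at
\[
q(t)=q+\bigl(t,\;t^{\Delta+1},\;\ldots,\;t^{(\Delta+1)^{d-1}}\bigr)
\]
for infinitesimal $t>0$.
No such polynomial vanishes identically on this curve, so each sign is nonzero and is found in $O(1)$ time.
For small $t$, all points close enough to $q(t)$ follow the same computation.
The answer is therefore correct for points arbitrarily close to $q$.
Thus a query on a cell boundary is answered with one of the cells whose closure contains it.

We call the last coordinate {\em vertical}.
A {\em prism} in $\R^0$ is a point.
A prism in $\R^d$ is a set
\[
\sigma=\{(x,y): x\in\sigma_0,\ \xi(x)<y<\xi'(x)\},
\]
where the {\em base} $\sigma_0$ is a prism in $\R^{d-1}$, and $\xi<\xi'$ are continuous functions or constants $\pm\infty$.
The vertical interval over $x\in\sigma_0$ is the {\em fibre} of $x$.
A prism is open and homeomorphic to $\R^d$.
The full-dimensional cells of a cylindrical algebraic decomposition are prisms, and they can be searched by $d$ binary searches.
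This gives the following.

\begin{lemma}[\cite{bpr06,cs90}]
\label{lem:cad}
Given $s\ge 2$ sets of constant complexity in $\R^d$, there are $s^{O(1)}$ disjoint prisms of constant complexity that cover almost all of $\R^d$, each contained in or disjoint from each of the sets.
The prism containing a query point can be found in $O(\lg s)$ time using $s^{O(1)}$ words.
\end{lemma}

\subsection{Polynomial Partitioning}

The next lemma is due to Guth~\cite{gu15}; we use the form given in~\cite{aaez21}.
The bound on the number of components is Warren's~\cite{wa68}.

\begin{lemma}
\label{lem:guth}
Let $\Gamma$ be a collection of $m$ sets in $\R^d$, each of constant complexity and of dimension at most $d-2$.
For every integer $D\ge1$ there is a nonzero polynomial $f$ of degree at most $D$ such that $\R^d\setminus Z(f)$ has at most $CD^d$ components, each meeting at most $Cm/D^2$ members of $\Gamma$.
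The constant $C$ does not depend on $D$ or $m$.
\end{lemma}

\subsection{Graph Separators}

Let $0<\alpha<1$.
A graph is {\em $\alpha$-separable} if the following holds for every subgraph with $m$ vertices and every set $X$ of its vertices.
After deleting $O(m^\alpha)$ vertices, the rest of the subgraph can be split into two parts with no edge between them, each containing at most $2|X|/3$ vertices of $X$.

\begin{lemma}[\cite{lt79}]
\label{lem:lt}
Planar graphs are $1/2$-separable.
\end{lemma}

\section{Point Location in Arbitrary Subdivisions}
\label{sec:general}

In this section we prove the main result.
We first restate point location as the evaluation of an integer-valued function.
We then show how to partition space, how to search the objects that slice a region, and how to separate those objects from the others.

\subsection{Instances and Ridges}

The induction on the dimension will produce curved objects even when the input is polyhedral, so we treat two problems together.
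A family of sets is {\em laminar} if any two of its members are disjoint or nested.

\begin{definition}
An {\bf instance} is a triple $(\tau,L,\lambda)$.
Here $\tau\subseteq\R^d$ is a connected open set of constant complexity, $L$ is a list of objects with integer weights, and $\lambda$ is the function to be evaluated.
The {\bf size} of the instance is $|L|$.
There are two kinds.
\begin{itemize}
\item In a {\bf facet instance}, the objects are the facets of a polyhedral subdivision, none of them vertical.
The integer-valued function $\lambda$ is defined and locally constant on $\tau\setminus\bigcup L$.
At each point of $\tau$ in the relative interior of a facet $F$, the value of $\lambda$ just below $F$ exceeds its value just above $F$ by the weight $w_F$.
\item In a {\bf laminar instance}, the objects form a laminar family of sets of constant complexity, and $\lambda=c+\sum_{A\in L}w_A\one_A$ for some integer $c$.
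\end{itemize}
\end{definition}

If $L$ is empty then $\lambda$ is constant, since $\tau$ is connected.

We give each object a {\em ridge}, a set of constant complexity and of dimension at most $d-2$.
The ridge of a facet is its relative boundary.
For a set $A$ in a laminar instance, let $p_A$ be a nonzero square-free polynomial of constant degree that vanishes on the boundary of $A$.
Rotate the coordinates generically, once for the whole instance, so that every irreducible factor of every $p_A$ involves the vertical variable $y$.
Then $p_A$ and $\partial p_A/\partial y$ have no common factor, so their common zero set has dimension at most $d-2$.
This set is the ridge of $A$.
Away from the ridge, $Z(p_A)$ is locally the graph of a smooth function of the first $d-1$ coordinates.

\subsection{Partitioning Space by the Ridges}

\begin{lemma}
\label{lem:partition}
Let $\tau\subseteq\R^d$ be an open set of constant complexity, let $\Gamma$ be a collection of $m$ ridges, let $k\ge2$, and fix $\eta>0$.
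Almost all of $\tau$ can be covered by $O(k^{d/2+\eta})$ disjoint prisms of constant complexity contained in $\tau$, each meeting at most $m/k$ ridges.
The prism containing a query point can be found in $O(\lg k)$ time using $O(k^{d/2+\eta})$ words.
\end{lemma}

\begin{proof}
Choose a constant $D$ so large that $D^2>C$ and $\log(CD^d)/\log(D^2/C)\le (d+\eta)/2$, where $C$ is the constant of Lemma~\ref{lem:guth}.
We build a tree whose root has the list $\Gamma$.
At each node we apply Lemma~\ref{lem:guth} to the list of the node.
The node gets one child for each component of $\R^d\setminus Z(f)$, and the list of the child consists of those ridges of the parent's list that meet the component.
We stop at depth $h=\lceil\log k/\log(D^2/C)\rceil$.
Every leaf then has at most $m/k$ ridges in its list, and there are at most $(CD^d)^h=O(k^{(d+\eta)/2})$ leaves.

The {\em region} of a leaf is the intersection of $\tau$ with the $h$ components on its root path.
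The regions are disjoint and cover almost all of $\tau$.
A ridge that meets a region is in the list of its leaf.
For each leaf, apply Lemma~\ref{lem:cad} to these $h+1$ sets and keep the prisms that lie in the region.
This multiplies the count by $(\lg k)^{O(1)}$, which is $O(k^{\eta/2})$.

A query descends the tree in $O(1)$ time per level, and then searches the prisms of the leaf it reaches. \qed
\end{proof}

\subsection{Searching among Sheets}

A {\em sheet} in a prism $\sigma$ is a nonempty connected set $P\subseteq\sigma$ of constant complexity that is closed in $\sigma$ and is locally the graph of a smooth function of the first $d-1$ coordinates.

A connected hypersurface that is closed in a simply connected manifold separates it into exactly two components~\cite[Chapter~4]{hi76}.
Hence $\sigma\setminus P$ has two components, the {\em sides} of $P$.
As $P$ is connected, the points just below $P$ all lie in one side $P^-$, and the points just above $P$ all lie in the other side $P^+$.
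Going up a fibre, we can cross $P$ only from $P^-$ to $P^+$, and therefore at most once.
So each side meets each fibre in an initial or a final segment, which may be empty or the whole fibre.

Two sheets are {\em noncrossing} if some side of one is disjoint from some side of the other.
They are allowed to touch or overlap.

\begin{lemma}
\label{lem:noncrossing}
If a sheet $P$ lies in the closure of one side of a sheet $Q$, then $P$ and $Q$ are noncrossing.
In particular, disjoint sheets are noncrossing.
\end{lemma}

\begin{proof}
The other side of $Q$ is connected and disjoint from $P$.
It therefore lies in one side of $P$ and misses the other. \qed
\end{proof}

The next lemma is the step that lowers the dimension.

\begin{lemma}
\label{lem:sheets}
Suppose that laminar instances of size $m$ in $\R^{d-1}$ can be evaluated almost everywhere in $O(\lg m)$ time using $S(m)$ words.
Let $\mathcal P$ be a family of $m$ pairwise noncrossing sheets with integer weights in a prism $\sigma\subseteq\R^d$ of constant complexity.
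Then $\sum_{P\in\mathcal P}w_P\one_{P^-}$ can be evaluated almost everywhere on $\sigma$ in $O(\lg m)$ time using $O(S(m)+m)$ words.
\end{lemma}

\begin{proof}
Fix a point $o\in\sigma$ on no sheet, and let $S_P$ be the side of $P$ that does not contain $o$.
We claim that the sets $S_P$ form a laminar family.
Given $P$ and $Q$, some side of $P$ is disjoint from some side of $Q$, and these are not both the sides containing $o$.
If they are $S_P$ and $S_Q$, we are done.
Otherwise $S_P$, say, misses the side of $Q$ that contains $o$.
Since $S_P$ is open, it also misses $Q$, and so $S_P\subseteq S_Q$.

Arrange the sets $S_P$ in a tree by inclusion, with $\sigma$ at the root and with equal sets ordered arbitrarily.
The sets containing a point $q$ form a path from the root; let $v(q)$ be its last node.
For almost every $q$, the node $v(q)$ determines the side of every sheet on which $q$ lies.
We store the required sum at each node, so it remains to find $v(q)$.

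Let $\sigma_0$ be the base of $\sigma$.
Let $B_P$ be the set of $x\in\sigma_0$ such that $S_P$ contains every point of the fibre of $x$ that is sufficiently close to its lower end.
Each $B_P$ has constant complexity.
Inclusion and disjointness pass from the sets $S_P$ to the sets $B_P$, so these form a laminar family in $\R^{d-1}$.
For fixed $x$, the sheets $P$ with $x\in B_P$ are exactly those for which $S_P$ contains one particular point low enough in the fibre.
Together with the root they form a path in our tree; let $v_{\rm low}(x)$ be its last node.

Number the nodes, giving $0$ to the root.
Give $B_P$ the weight equal to the number of $S_P$ minus the number of its parent.
The total weight of the sets $B_P$ containing $x$ telescopes to the number of $v_{\rm low}(x)$.
Thus $v_{\rm low}(x)$ is found by evaluating one laminar instance in $\R^{d-1}$.
We define and compute $v_{\rm high}(x)$ in the same way from the upper ends of the fibres.

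Now let $q=(x,y)$.
A set $S_P$ that contains $q$ contains either all of the fibre below $q$ or all of the fibre above $q$.
Hence $v(q)$ is an ancestor of $v_{\rm low}(x)$ or of $v_{\rm high}(x)$, where a node counts as its own ancestor.
On each of these two root paths, the sets containing $q$ form a prefix.
We find the end of each prefix by binary search, using a linear-space structure for constant-time level ancestors~\cite{bf04}.
Each step tests membership in one set of constant complexity.
The deeper of the two nodes found is $v(q)$. \qed
\end{proof}

\subsection{Splitting an Instance inside a Prism}

Call an object {\em narrow} in a prism if its ridge meets the prism, and {\em wide} otherwise.
We show that the wide objects can be subtracted from $\lambda$.

\begin{lemma}
\label{lem:split}
Let $(\tau,L,\lambda)$ be an instance, let $\sigma\subseteq\tau$ be a prism of constant complexity, and let $L'$ be the list of objects that are narrow in $\sigma$.
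There is an instance $(\sigma,L',\lambda')$ of the same kind, and a family $\mathcal P$ of $O(|L|)$ pairwise noncrossing weighted sheets in $\sigma$, such that
\[
\lambda=\lambda'+\sum_{P\in\mathcal P}w_P\one_{P^-}\qquad\text{almost everywhere on }\sigma.
\]
\end{lemma}

\begin{proof}
Consider first a facet instance.
If $F$ is wide, then $F\cap\sigma$ lies in the relative interior of $F$ and is closed in $\sigma$.
Its $O(1)$ components are therefore sheets.
We put them in $\mathcal P$, each with weight $w_F$.
No sheet meets another facet, so the sheets are pairwise disjoint, and hence noncrossing.

Let $\lambda'=\lambda-\sum_P w_P\one_{P^-}$.
A point of a sheet $P$ has a neighbourhood that meets no other facet.
In this neighbourhood, $\lambda$ and $w_P\one_{P^-}$ have the same jump across $P$.
So $\lambda'$ extends to a locally constant function on $\sigma\setminus\bigcup L'$.
The subtracted sum is constant near each point of a narrow facet, so the jumps across narrow facets are unchanged.
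Thus $(\sigma,L',\lambda')$ is a facet instance.

Now consider a laminar instance, and let $A$ be wide.
The $O(1)$ components of $Z(p_A)\cap\sigma$ are sheets, and $\one_A$ is locally constant away from them.
For such a sheet $P$, let $e_P\in\{-1,0,1\}$ be the value of $\one_A$ just below $P$ minus its value just above $P$.
This difference is locally constant along $P$, so it is well defined.
The function $\one_A-\sum_P e_P\one_{P^-}$, summed over the sheets of $A$, has no jump across any of them.
It is therefore equal to a constant almost everywhere on $\sigma$.
We put the sheets with $e_P\ne0$ in $\mathcal P$, with weights $w_Ae_P$.
What remains of $\lambda$ is a constant plus $\sum_{A\in L'}w_A\one_A$, and we take this as $\lambda'$.

We must check that two sheets $P,Q\in\mathcal P$ are noncrossing.
If they come from the same object, they are disjoint.
Otherwise let them come from $A$ and $B$.
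Since $A$ and $B$ are disjoint or nested, we can choose $X\in\{A,\R^d\setminus A\}$ and $Y\in\{B,\R^d\setminus B\}$ with $X\cap Y=\emptyset$.

As $e_P\ne0$, either the points just below $P$ or the points just above $P$ belong to $X$.
As $P$ is connected, these points lie in a single component $V$ of $\sigma\setminus Z(p_A)$.
So $V\subseteq X$, and $P$ lies in the closure of $V$.
As $e_Q\neq 0$, every neighbourhood of a point of $Q$ meets $Y$.
The open set $V$ misses $Y$, and hence it misses $Q$.
Being connected, $V$ lies in one side of $Q$.
Thus $P$ lies in the closure of that side, and Lemma~\ref{lem:noncrossing} applies. \qed
\end{proof}

\subsection{The Data Structure}

\begin{lemma}
\label{lem:instance}
For every fixed $d\ge2$ and $\eps>0$, an instance of size $n\ge1$ in $\R^d$, of either kind, can be evaluated almost everywhere in $O(\lg n)$ time using $O(n^{d/2+\eps})$ words.
\end{lemma}

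\begin{proof}
We use induction on $d$.
A laminar instance of size $m$ in $\R^1$ is solved by binary search among $O(m)$ endpoints.
For $d\ge3$, the induction hypothesis with $\eps=1/2$ solves laminar instances in $\R^{d-1}$ with $O(m^{d/2})$ words.
So for every $d\ge2$, Lemma~\ref{lem:sheets} handles $m$ sheets in $O(\lg m)$ time with $O(m^{d/2})$ words.

Let $\delta,\eta>0$ be small constants, and let $k=\max\{2,\lceil n^\delta\rceil\}$.
We build a tree of instances, with the same $k$ at every node.
A node whose list is empty is a leaf, and stores the constant value of its function.
At any other node $(\tau,L,\lambda)$, apply Lemma~\ref{lem:partition} to $\tau$ and the ridges of $L$.
For each resulting prism $\sigma$, apply Lemma~\ref{lem:split}.
Store the structure of Lemma~\ref{lem:sheets} for the sheets, and make $(\sigma,L',\lambda')$ a child of the node.

A node at depth $j$ has at most $n/k^j$ objects.
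Thus every internal node has $k^j\le n$, and the depth of the tree is at most $1/\delta+1$.
The complexity of the prisms grows from one level to the next, but it remains constant because there are only $O(1)$ levels.

To evaluate $\lambda(q)$, we find the prism containing $q$, evaluate the sum over its sheets, and add the value returned by the corresponding child.
Each of the $O(1)$ levels takes $O(\lg n)$ time.

There are $O(k^{j(d/2+\eta)})$ nodes at depth $j$.
An internal one uses $O\bigl(k^{d/2+\eta}(n/k^j)^{d/2}\bigr)$ words for its partition and its sheet structures.
The total at depth $j$ is therefore
\[
O\bigl(k^{d/2+\eta}\,k^{j\eta}\,n^{d/2}\bigr)=O\bigl(k^{d/2+\eta}\,n^{d/2+\eta}\bigr),
\]
which is $O(n^{d/2+\eps})$ when $\delta$ and $\eta$ are small enough. \qed
\end{proof}

Our main result follows.

\begin{theorem}
\label{thm:main}
For every fixed $d\ge2$ and $\eps>0$, point location in a polyhedral subdivision of $\R^d$ with $n$ facets can be supported in $O(\lg n)$ time using $O(n^{d/2+\eps})$ words.
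\end{theorem}

\begin{proof}
Choose coordinates in which no facet is vertical.
Number the cells, and let $\lambda(q)$ be the number of the cell containing $q$.
The relative interior of a facet $F$ is connected and meets no other facet.
Hence one cell lies just below all of it, and one cell lies just above all of it.
Let $w_F$ be the difference of their numbers.
This defines a facet instance on $\tau=\R^d$, and we apply Lemma~\ref{lem:instance}. \qed
\end{proof}

Disjoint sets form a laminar family.
Giving the $i$th set the weight $i$ yields a version for curved cells.

\begin{corollary}
Given $n$ pairwise disjoint semi-algebraic sets of constant complexity in $\R^d$, $d\ge 2$, a structure of $O(n^{d/2+\eps})$ words finds in $O(\lg n)$ time the set containing a query point, or reports that there is none.
Queries on boundaries are resolved as in Section~\ref{sec:semi}.
\end{corollary}

The remaining sections use the following form of the result.
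Its cost depends only on the boundaries between groups of simplices.

\begin{corollary}
\label{cor:labels}
Let $T$ be a triangulation of a convex polytope in $\R^d$ in which every $d$-simplex has an integer label.
Let $\tau$ be a convex open subset of the polytope, of constant complexity.
Suppose that $m$ facets of $T$ meet $\tau$ and separate simplices with different labels.
Then the label at a query point in $\tau$ can be found in $O(\lg m)$ time using $O(1+m^{d/2+\eps})$ words.
\end{corollary}

\begin{proof}
Let $L$ consist of these $m$ facets, and consider a point of $\tau$ on none of them.
The simplices containing this point are connected through facets that contain it, so they all have the same label.
Thus the label is locally constant on $\tau\setminus\bigcup L$.
In generic coordinates it defines a facet instance. \qed
\end{proof}

\section{Point Location in Three-Dimensional Convex Subdivisions}
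\label{sec:convex}

Let $T$ be a triangulation, with $n$ tetrahedra, of a convex polytope $\Omega\subset\R^3$ that has $O(1)$ facets.
This covers convex subdivisions in general.
Barycentric subdivision turns a convex cell complex with $n$ edge--facet incidences into $O(n)$ tetrahedra.
An unbounded complex can first be cut into eight octants, each of which is mapped projectively onto a tetrahedron.

We cut space into nested horizontal slabs.
In a thin slab few tetrahedra have a vertex, and the others form a planar graph, which we divide into groups with a small total boundary.
A query starts in a thin slab and moves to thicker ones, identifying a smaller group each time.
Simplifying whatever does not change during an interval is a familiar idea in offline dynamic graph algorithms~\cite{ep94}.

\subsection{Dividing a Graph with Marked Vertices}

The next lemma follows Frederickson's construction of $r$-divisions~\cite{fr87}.
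We include a proof because we need to control a prescribed set of marked vertices as well.

\begin{lemma}
\label{lem:division}
Let $H$ be an $\alpha$-separable graph of bounded degree with at most $n$ vertices.
There is a constant $c$, depending only on $\alpha$, the degree bound and the separator constant, for which the following holds.
Given a vertex set $Y$ and numbers $r\ge1$ and $M\ge cr^\alpha$, we can delete a vertex set $Z$ and partition the rest into {\bf pieces}, with no edges between pieces, so that:
\begin{enumerate}
\item[(a)] each piece has at most $r$ vertices, of which at most $M$ are {\bf special}, meaning that they belong to $Y$ or have a neighbour in $Z$;
\item[(b)] both $|Z|$ and the number of pieces are at most $c\,(1+n/r^{1-\alpha}+|Y|r^\alpha/M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a single piece.
While some piece has more than $r$ vertices, split it by a separator that balances all its vertices.
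For each $i\ge0$, the pieces with size in $(r(3/2)^i,r(3/2)^{i+1}]$ that arise in this process are disjoint.
Summing over $i$, this phase makes $O(n/r)$ splits and deletes $O(n/r^{1-\alpha})$ vertices.
It leaves $O(|Y|+n/r^{1-\alpha})$ special vertices.

Next, while some piece has $x>M$ special vertices, split it by a separator that balances its special vertices.
The separator has $O(r^\alpha)$ vertices, so for large enough $c$ it creates at most $M/8$ new special vertices, all within the piece.
Let $\Phi$ be the sum over all pieces of $\max\{0,y-M/4\}$, where $y$ is the number of special vertices in the piece.
The piece being split contributes $x-M/4$.
If both new pieces contribute to $\Phi$, together they contribute at most $x+M/8-M/2$.
Otherwise they contribute at most $2x/3+M/8-M/4$.
In either case $\Phi$ drops by at least $M/8$.
Hence this phase makes $O((|Y|+n/r^{1-\alpha})/M)$ splits, each deleting $O(r^\alpha)$ vertices, and (b) follows. \qed
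\end{proof}

\subsection{Slabs and Groups}

An {\em event} is a pair consisting of a tetrahedron and one of its vertices.
Sort the $N=4n$ events by the height of the vertex.
Let $\delta>0$ be a small constant and let $k=\lceil N^\delta\rceil$.
A {\em scale} is a power $u$ of $k$, ranging from the smallest power that is at least $\sqrt N$ to the smallest power that exceeds $N$.
There are $O(1/\delta)$ scales.

At scale $u$, cut space by the horizontal planes through every $u$th event.
This produces $O(1+N/u)$ open {\em slabs}, each containing fewer than $u$ events.
The largest scale has one slab, the {\em root}, which is all of space.
Every other slab lies in a slab of scale $ku$, its {\em parent}.

A tetrahedron is {\em active} in a slab $w$ if it has a vertex in $w$.
It is {\em stable} in $w$ if it meets $w$ but is not active.
Let $H_w$ be the graph on the stable tetrahedra in which two are adjacent if they share a facet that meets $w$.

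\begin{lemma}
The graph $H_w$ is planar and has maximum degree at most $4$.
\end{lemma}

\begin{proof}
Fix a horizontal plane inside $w$.
A stable tetrahedron has vertices on both sides of this plane, so it meets the plane in a convex polygon.
These polygons have disjoint interiors.
A shared facet that meets $w$ also has vertices on both sides, so it meets the plane in a common edge of two polygons.
Thus $H_w$ is a subgraph of the dual of a planar subdivision.
The degree bound holds because a tetrahedron has four facets. \qed
\end{proof}

For each slab $w$ we now partition the tetrahedra meeting $w$ into {\em groups}.
There will be a set $Z_w$ of tetrahedra, containing all the active ones, each of which is a group by itself.
The other groups will be pieces of $H_w$.
We maintain the invariant that $|Z_w|=O(u)$ at scale $u$.

At the root, $Z_w$ contains every tetrahedron.
Consider any other slab $w$, of scale $u$ and with parent $p$.
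Let $Y$ be the set of stable tetrahedra that belong to $Z_p$ or share a facet with an active tetrahedron.
Then $|Y|=O(ku)$.
Apply Lemma~\ref{lem:division} to $H_w$ with
\[
\alpha=1/2,\qquad r=(N/u)^2,\qquad M=ckN/u,
\]
and let $Z_w$ consist of the deleted tetrahedra together with the active ones.
By part (b), $|Z_w|=O(u)$, and there are $O(u)$ pieces.
The hidden constant may grow from one scale to the next, which is harmless as there are $O(1)$ scales.
Each piece has at most $M$ special tetrahedra, and all pieces together have $O(ku)$.

\begin{lemma}
\label{lem:step}
Let $G$ be a piece of $w$ with $m$ special tetrahedra, and fix $\eta>0$.
Given a point of $w$ that lies in a tetrahedron of $G$, the group of that tetrahedron in the parent slab $p$ can be found in $O(\lg m)$ time using $O(1+m^{3/2+\eta})$ words.
\end{lemma}

\begin{proof}
Label each tetrahedron of $G$ with a positive integer that identifies its group in $p$.
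Label all other tetrahedra $0$.
Let $\tau$ be the intersection of $w$ with the interior of $\Omega$.
Consider a facet that meets $\tau$ and separates tetrahedra $t\in G$ and $t'$ with different labels.

If $t'\notin G$, then $t'\in Z_w$, because different pieces are not adjacent.
In this case $t$ is special.
If $t'\in G$, then $t$ and $t'$ lie in different groups of $p$ and share a facet that meets $p$.
So one of them belongs to $Z_p$, and is therefore special.
Hence there are at most $4m$ such facets, and Corollary~\ref{cor:labels} applies. \qed
\end{proof}

\subsection{Searching the Slabs}

\begin{theorem}
\label{thm:convex}
For every fixed $\eps>0$, point location in a convex subdivision of $\R^3$ of size $n$ can be supported in $O(\lg n)$ time using $O(n^{5/4+\eps})$ words.
\end{theorem}

\begin{proof}
We store the structure of Lemma~\ref{lem:step} for every piece of every slab.
For each slab $w$ of the smallest scale, we also store a structure that finds the group containing a query point.
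Every facet that meets $w$ and separates two groups belongs to a tetrahedron of $Z_w$.
So Corollary~\ref{cor:labels} provides this structure with $O(u^{3/2+\eta})$ words.

A query first tests whether $q$ lies in $\Omega$.
It finds the slab of the smallest scale containing $q$ by binary search, and then the group containing $q$ in that slab.
While the current group is a piece, it uses Lemma~\ref{lem:step} to move to the parent slab.
It stops on reaching a single tetrahedron of some $Z_w$, which happens at the root at the latest.
There are $O(1)$ steps, each taking $O(\lg n)$ time.

At the smallest scale we have $u\le k\sqrt N$, so the initial structures occupy
\[
O(N/u)\cdot O(u^{3/2+\eta})=O\bigl(N\,(k\sqrt N)^{1/2+\eta}\bigr)
\]
words.
The pieces of one slab of scale $u$ occupy $O(ku\cdot M^{1/2+\eta})$ words, where $M=ckN/u\le ck\sqrt N$.
The $O(N/u)$ slabs of this scale therefore occupy $O\bigl(kN\,(k\sqrt N)^{1/2+\eta}\bigr)$ words.
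For small enough $\delta$ and $\eta$, the total is $O(n^{5/4+\eps})$. \qed
\end{proof}

\section{An Index of Sublinear Size}

When the whole dual graph has small separators, slabs are unnecessary and the space can be made sublinear.
As in~\cite{bchmm}, we are free to permute the input, and we count only the additional storage.

\begin{theorem}
\label{thm:index}
Let $T$ be a triangulation, with $n$ simplices, of a convex polytope in $\R^d$ that has $O(1)$ facets.
Suppose that the dual graph of $T$ is $\alpha$-separable for some $\alpha<2/d$.
Then the simplices can be ordered so that an index of $O(n/\lg^{\gamma}n)$ words supports point location in $O(\lg n)$ time, for some constant $\gamma>0$.
\end{theorem}

\begin{proof}
Let $\delta,\eta>0$ be small constants.
Put $r_0=\lg n$ and $r_{i+1}=r_i^{1+\delta}$, and let $\ell$ be the first index with $r_\ell\ge n$.
For each $i<\ell$ we apply Lemma~\ref{lem:division} to the whole dual graph with $r=r_i$, obtaining a set $Z_i$ and the pieces of {\em level} $i$.
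At level $0$ we take $Y=\emptyset$ and $M=cr_0^\alpha$.
At level $i+1$ we take $Y=Z_i$ and $M=2cr_i^{\alpha+\delta}$, which is at least $cr_{i+1}^\alpha$.

By part (b) of the lemma and induction, $|Z_i|$ and the number of pieces of level $i$ are at most $4cn/r_i^{1-\alpha}$.
Indeed, the first two terms of the bound in (b) contribute at most $2cn/r_{i+1}^{1-\alpha}$ at level $i+1$, and so does the third.
Level $\ell$ consists of one piece containing every simplex, with $Z_\ell=\emptyset$.
Its special simplices are those of $Z_{\ell-1}$, and there are $O(r_{\ell-1}^{\alpha+\delta})$ of them since $n\le r_{\ell-1}^{1+\delta}$.

The groups of level $i$ are its pieces and the single simplices of $Z_i$.
For a piece $G$ of level $i+1$, label each simplex of $G$ by its group at level $i$, and label all other simplices $0$.
As in Lemma~\ref{lem:step}, every facet between different labels belongs to a special simplex of $G$.
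We store the structure of Corollary~\ref{cor:labels} for this labeling.
Each piece has $O(r_i^{\alpha+\delta})$ special simplices, and the whole level has $O(n/r_i^{1-\alpha})$.
Level $i+1$ therefore occupies
\[
O\Bigl(\frac{n}{r_i^{1-\alpha}}\cdot r_i^{(\alpha+\delta)(d/2-1+\eta)}\Bigr)=O(n/r_i^{\gamma})
\]
words, where $\gamma=1-\alpha-(\alpha+\delta)(d/2-1+\eta)$.
As $\delta$ and $\eta$ tend to $0$, $\gamma$ tends to $1-\alpha d/2>0$.
Summing over $i$ gives $O(n/r_0^\gamma)$ words.

We order the simplices so that each piece of level $0$ is contiguous, and record where it begins and ends.
This takes $O(n/r_0^{1-\alpha})$ further words.
A query descends from level $\ell$ until it reaches a single simplex or a piece of level $0$, which it then scans.
The time is $O(r_0+\sum_{i<\ell}\lg r_i)$.
This is $O(\lg n)$, because the numbers $\lg r_i$ grow geometrically. \qed
\end{proof}

In three dimensions the theorem applies whenever $\alpha<2/3$.
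One example is a mesh with the combinatorial structure of a constant number of layers over a planar triangulation, with each triangular prism split into $O(1)$ tetrahedra.
Here $\alpha=1/2$, however thin or twisted the tetrahedra may be.

\section{Conclusion}

We have lowered the space needed for logarithmic-time point location in $\R^d$ from $O(n^{d-1})$ to $O(n^{d/2+\eps})$, and to $O(n^{5/4+\eps})$ for convex subdivisions of $\R^3$.
For meshes with sufficiently small separators, logarithmic time needs only an index of sublinear size.

These results do not settle Problem~13 of~\cite{topp}, and we prove no lower bounds.
The gap between $n$ and $n^{5/4}$ arises in Lemma~\ref{lem:step}, which treats the facets inside a piece as arbitrary triangles and ignores the convex cells between them.
A second question is whether the exponent $d/2$ can be reduced for $d\ge4$.
In these dimensions two generic flats of dimension $d-2$ intersect, so the ridges of a subdivision are far from generic.
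Our proof makes no use of this fact.

\begin{thebibliography}{99}

\bibitem{aaez21} P.~K. Agarwal, B.~Aronov, E.~Ezra, and J.~Zahl. Efficient algorithm for generalized polynomial partitioning and its applications. {\em SIAM J. Comput.}, 50(2), 2021.

\bibitem{ams20} B.~Aronov, E.~Y. Miller, and M.~Sharir. Eliminating depth cycles among triangles in three dimensions. {\em Discrete Comput. Geom.}, 64, 2020.

\bibitem{bpr06} S.~Basu, R.~Pollack, and M.-F. Roy. {\em Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.

\bibitem{bf04} M.~A. Bender and M.~Farach-Colton. The level ancestor problem simplified. {\em Theoret. Comput. Sci.}, 321(1), 2004.

\bibitem{bchmm} P.~Bose, E.~Y. Chen, M.~He, A.~Maheshwari, and P.~Morin. Succinct geometric indexes supporting point location queries. {\em ACM Trans. Algorithms}, 8(2), 2012. arXiv:0805.4147.

\bibitem{cp09} T.~M. Chan and M.~P\v{a}tra\c{s}cu. Transdichotomous results in computational geometry, I: Point location in sublogarithmic time. {\em SIAM J. Comput.}, 39(2), 2009.

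\bibitem{ch84} B.~Chazelle. Convex partitions of polyhedra: A lower bound and worst-case optimal algorithm. {\em SIAM J. Comput.}, 13(3), 1984.

\bibitem{ch85} B.~Chazelle. How to search in history. {\em Information and Control}, 64, 1985.

\bibitem{cs90} B.~Chazelle and M.~Sharir. An algorithm for generalized point location and its applications. {\em J. Symbolic Comput.}, 10, 1990.

\bibitem{topp} E.~D. Demaine, J.~S.~B. Mitchell, and J.~O'Rourke, editors. The Open Problems Project. Problem 13: Point location in 3D subdivision.

\bibitem{egs86} H.~Edelsbrunner, L.~J. Guibas, and J.~Stolfi. Optimal point location in a monotone subdivision. {\em SIAM J. Comput.}, 15(2), 1986.

\bibitem{ep94} D.~Eppstein. Offline algorithms for dynamic minimum spanning tree problems. {\em J. Algorithms}, 17(2), 1994.

\bibitem{es22} E.~Ezra and M.~Sharir. On ray shooting for triangles in 3-space and related problems. {\em SIAM J. Comput.}, 51(4), 2022.

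\bibitem{fr87} G.~N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. {\em SIAM J. Comput.}, 16(6), 1987.

\bibitem{gt98} M.~T. Goodrich and R.~Tamassia. Dynamic trees and dynamic point location. {\em SIAM J. Comput.}, 28(2), 1998.

\bibitem{gu15} L.~Guth. Polynomial partitioning for a set of varieties. {\em Math. Proc. Cambridge Philos. Soc.}, 159(3), 2015.

\bibitem{gk15} L.~Guth and N.~H. Katz. On the Erd\H{o}s distinct distances problem in the plane. {\em Ann. of Math.}, 181(1), 2015.

\bibitem{hi76} M.~W. Hirsch. {\em Differential Topology}. Springer, 1976.

\bibitem{ki83} D.~G. Kirkpatrick. Optimal search in planar subdivisions. {\em SIAM J. Comput.}, 12(1), 1983.

\bibitem{lt79} R.~J. Lipton and R.~E. Tarjan. A separator theorem for planar graphs. {\em SIAM J. Appl. Math.}, 36(2), 1979.

\bibitem{lz17} L.~Loiskekoski and G.~M. Ziegler. Simple polytopes without small separators. {\em Israel J. Math.}, 221, 2017.

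\bibitem{pe96} M.~Pellegrini. On point location and motion planning among simplices. {\em SIAM J. Comput.}, 25(5), 1996.

\bibitem{pt92} F.~P. Preparata and R.~Tamassia. Efficient point location in a convex spatial cell-complex. {\em SIAM J. Comput.}, 21(2), 1992.

\bibitem{st86} N.~Sarnak and R.~E. Tarjan. Planar point location using persistent search trees. {\em Commun. ACM}, 29(7), 1986.

\bibitem{wa68} H.~E. Warren. Lower bounds for approximation by nonlinear manifolds. {\em Trans. Amer. Math. Soc.}, 133, 1968.

\end{thebibliography}

\end{document}
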